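# The $\Phi^4_3$ measure as a scaling limit of the nearest-neighbour Ising model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the $\Phi^4_3$ measure from a fixed short-range Hamiltonian: the nearest-neighbour Ising model in any dimension $d\ge5$, on a torus with three long directions. Throughout the critical window, every limit point of the magnetisation field is a $\Phi^4_3$ field with non-zero coupling. Earlier derivations require a nonlinearity that tends to zero or an interaction range that tends to infinity. The proof computes no counterterm. It rests on a rigidity theorem, which characterises $\Phi^4_3$ among limits of ferromagnets by its response to a change of mass.

**Keywords:** universality, $\Phi^4_3$ measure, Ising model, dimensional reduction, flow equation, random currents.

**Contents.** 1 Introduction. 2 Analysis of the mesoscopic field. 3 Rigidity of the mass flow. 4 Convergence of the energy and a-priori bounds. A Correlation inequalities and random currents. B Tree bounds.

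## 1 Introduction

Our model is the nearest-neighbour Ising ferromagnet
$$\langle F\rangle_\beta=\frac1Z\sum_{\sigma\in\{\pm1\}^\Lambda}F(\sigma)\exp\Big(\beta\sum_{\{x,y\}:x\sim y}\sigma_x\sigma_y\Big),\qquad \Lambda=\mathbb Z_L^3\times\mathbb Z_N^{d-3},$$
with $1\ll N\ll L$. Write $V=|\Lambda|$ and $\bar x=(x_1,x_2,x_3)/L\in\mathbb T^3=(\mathbb R/\mathbb Z)^3$. We study the field
$$\phi_N=V^{-3/4}\sum_{x\in\Lambda}\sigma_x\delta_{\bar x}.$$

The scaling can be guessed as follows. For $d>4$ and $\beta$ near its critical value, a coarse-grained spin $s$ should have energy $\sum_x(|\nabla s|^2+\theta s^2+gs^4)$, with $g$ of order one. Substituting $s_x=V^{-1/4}\phi(\bar x)$ gives
$$\int_{\mathbb T^3}\big(V^{1/2}L^{-2}|\nabla\phi|^2+V^{1/2}\theta\phi^2+g\phi^4\big).$$
The three terms balance when $L\asymp N^{d-3}$ and $\beta$ varies in a window of width $V^{-1/2}$.

The candidate limit is the $\Phi^4_3$ measure $\nu_{\lambda,r}$, with $\lambda>0$ and $r\in\mathbb R$. It is the weak limit, as $\varepsilon=2^{-n}\to0$, of the lattice measures
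$$\frac1Z\exp\Big(-\varepsilon^3\sum_{x\in\varepsilon\mathbb Z^3/\mathbb Z^3}\Big[\frac12|\nabla_\varepsilon\phi|^2+\frac{r-c_\varepsilon(\lambda)}2\phi^2+\frac\lambda4\phi^4\Big]\Big)\,d\phi,\tag{1.1}$$
where $c_\varepsilon(\lambda)$ is the usual divergent mass counterterm. The limit exists and is the invariant measure of the dynamic $\Phi^4_3$ model. See [HM] for small $\lambda$, and [GH] and [CGW, Section 6] in general.

**Assumption 1.**

a) $d\ge5$.

b) $N$ and $L$ are even, $N\to\infty$, and $L/N^{d-3}$ stays in a fixed compact subset of $(0,\infty)$.

c) $\beta_N$ is defined by $\langle\phi_N(1)^2\rangle_{\beta_N}=1$.

**Theorem 1.1 (Convergence of the field).** *Under Assumption 1 there is $C<\infty$ with the following property. Every sequence $N\to\infty$ has a subsequence, and numbers $z,\lambda,q\in[C^{-1},C]$ and $r\in\mathbb R$, such that for every $\tau\in\mathbb R$ the law of $z\phi_N$ at*
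$$\beta=\beta_N-\tau V^{-1/2}$$
*converges along this subsequence to $\nu_{\lambda,r+q\tau}$, weakly on $H^{-2}(\mathbb T^3)$. All moments of the tested field converge.*

We deduce this from a general criterion, Theorem 2.5, which identifies limits of ferromagnets with $\Phi^4_3$.

**Remark 1.2.** Only the shape of the domain and the temperature are tuned. The geometry makes the effective three-dimensional coupling small, but on the lattice scale there is no Gaussian field to expand around. The divergent counterterms are absorbed in $\beta_N$.

**Remark 1.3.** The subsequence serves only to fix the non-universal numbers $z,\lambda,q,r$. We do not prove that they are the same for all subsequences. We also do not treat $d=4$ or the Glauber dynamics.

The universality of $\Phi^4_3$ has so far been established in its *weak* form. Hairer and Xu [HX] treated reaction–diffusion equations with a vanishing polynomial nonlinearity, and Furlan and Gubinelli [FG] allowed general smooth ones. There are versions with non-Gaussian noise [SX], with general smoothing [EX], and in infinite volume [ZZ]. Among spin systems, the Ising–Kac dynamics converges to $\Phi^4_2$ [MW] and to $\Phi^4_3$ [GMW] as the range diverges. Mean-field blocks of spins were already used by Simon and Griffiths [SG]. In all of these results the microscopic model approaches a solvable one.

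In physics, low-dimensional $\Phi^4$ theories are expected to describe fixed models in confined geometries [G, BZ]. The closest rigorous work we know on the nearest-neighbour model is that of Liu, Panis and Slade [LPS]. It builds on [DP] and shows that the total spin on a cubic torus in $d\ge5$ is non-Gaussian in the critical window. It does not identify the limit. In our geometry the limit is moreover a singular field that needs renormalisation. To our knowledge, Theorem 1.1 is the first derivation of $\Phi^4_3$ from a fixed short-range Hamiltonian.

The proof has two main parts. Section 3 shows that a limit of ferromagnets satisfying mean-field bounds is $\Phi^4_3$, provided that a change of temperature acts on it as a change of mass. Section 4 verifies this property for the Ising model.

Several tools come from earlier work. The flow equation is a form of Polchinski's [P]. Its combination with the inequality of [DSS] goes back to Bauerschmidt and Dagallier [BD]. The reflected currents in Lemma 4.1 are those of Duminil-Copin and Panis [DP]. The multiscale second moment in Proposition 4.3 is adapted from Aizenman and Duminil-Copin [AD]. Lemma 3.3 is an analogue of the one-arm bound of [EGPS].

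## 2 Analysis of the mesoscopic field

The notation for Ising models and the inequalities we use are collected in Appendix A. A semicolon denotes a covariance. We write $P_j$ for the averaging projection onto the dyadic cubes of side $2^{-j}$, and $Q_j=\|P_j\phi\|_{L^2}^2$.

### 2.1 Admissible families

A *scheme* is a sequence of finite abelian groups $\Lambda=\mathbb Z_L^3\times F$, with $L\to\infty$, carrying Ising couplings and a field
$$J_r=J_0-rV^{-1/2}\mathsf A\quad(r\ge0),\qquad \phi=zV^{-3/4}\sum_x\sigma_x\delta_{\bar x}.$$
Here $z>0$ is fixed. For each $r$, far enough along the sequence, the symmetric matrices $J_r$ and $\mathsf A$ have non-negative entries and uniformly bounded row sums. They are invariant under translations and under the symmetries of the cube, and they vanish unless $|\bar x-\bar y|\le1/L$.

**Definition 2.1.** A family $(\mu_r)_{r\ge0}$, with cumulants $U_n$, is *admissible* if it is the limit of the laws of $\phi$ in a scheme and the following hold.

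- **(H1)** $\mu_r(e^{\phi(f)})\le\exp(C\|f\|_{H^{-1}}^2)$.
- **(H2)** $\chi_r:=\mu_r(\phi(1)^2)\asymp(1+r)^{-1}$. Far enough along the sequence, $J_r$ has a Simon–Lieb set contained in $\{|\bar x|\le C(1+r)^{-1/2}\}$.
- **(H3)** $\liminf_{r\to\infty}r^4|U_4(1,1,1,1)|>0$.
- **(H4)** There is $q>0$ such that, for every polynomial $F$ in finitely many smooth averages of $\phi$, the limit below exists and
$$\partial_r\mu_r(F)=-\frac q2\lim_{j\to\infty}\mu_r(F;Q_j).$$

Derivatives in $r$ are understood in integrated form.

Write $U_2(x,y)=\mathsf G_r(x-y)$. For $r\ge1$, (H1), (H2) and iteration of the Simon–Lieb inequality give
$$\hat{\mathsf G}_r(p)\lesssim r^{-1}\wedge|p|^{-2},\qquad\|\mathsf G_r\|_2\lesssim r^{-1/4},\qquad\int\mathsf G_r(x)e^{c\sqrt r|x|}dx\lesssim r^{-1}.\tag{2.1}$$
Appendix B then gives, for even $n\ge4$,
$$|U_n|\le\mathsf G_r^{\otimes n}*\mathfrak m_n,\qquad|U_4|\lesssim\int\prod_{i=1}^4\mathsf G_r(x_i-y)\,dy,\tag{2.2}$$
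where $\mathfrak m_n$ is a positive measure of mass at most $n!\,C^nr^{2-n/2}$. Neither (2.1) nor (2.2) uses (H3) or (H4).

We call the family *normalised, with coupling* $\lambda$, if $q=1$ and, as $r\to\infty$,
$$\hat{\mathsf G}_r(p)^{-1}-\hat{\mathsf G}_r(0)^{-1}\to|p|^2\ \text{ for each }p,\qquad r^4U_4(1,1,1,1)\to-6\lambda.\tag{2.3}$$

### 2.2 Identification of the limit

The next three statements are proved in Sections 3 and 4.

**Theorem 2.2 (Rigidity).** *Every admissible family becomes normalised, with some coupling $\lambda>0$, after $\phi$ and $r$ are multiplied by positive constants. These constants and $\lambda$ are bounded above and below in terms of the constants in Definition 2.1. If $\mu,\mu'$ are normalised with the same coupling, there is $a\in\mathbb R$ such that $\mu_r=\mu'_{r+a}$ whenever both are defined.*

**Proposition 2.3.** *Under Assumption 1, suppose that $\langle\phi_N(1)^2\rangle$ is bounded at some $\tau_0\le0$. Along a subsequence, the laws of $\phi_N$ at $\tau=\tau_0+r$ converge to an admissible family. Its constants do not depend on the subsequence.*

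**Proposition 2.4.** *For all $\lambda>0$ and $r_*\in\mathbb R$, the family $(\nu_{\lambda,r_*+r})_{r\ge0}$ is admissible and normalised, with coupling $\lambda$.*

**Theorem 2.5.** *Every normalised admissible family has the form $\mu_r=\nu_{\lambda,r+a}$.*

*Proof.* Apply Theorem 2.2 to $\mu$ and the family of Proposition 2.4. The susceptibility is strictly decreasing for large $r$, so the total shift of the mass does not depend on $r_*$. Let $r_*\to-\infty$. ∎

*Proof of Theorem 1.1.* Proposition 2.3 with $\tau_0=0$ and Theorem 2.5 give the subsequence, the constants, and convergence for $\tau\ge0$.

Let $\tau_*$ be the infimum of those $\tau$ for which $\chi^N_\tau=\langle\phi_N(1)^2\rangle$ is bounded along this subsequence. Lebowitz's inequality gives
$$|\partial_\tau(1/\chi^N_\tau)|\le2d,\tag{2.4}$$
so $\tau_*<0$. For $\tau_0\in(\tau_*,0)$, every limit point of the family $\tau\ge\tau_0$ is again a $\Phi^4_3$ family. Its parameters can be read off at large $\tau$, so they are the ones already found. Hence convergence holds for all $\tau>\tau_*$.

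If $\tau_*$ were finite, the limits of $\chi^N_\tau$ for $\tau>\tau_*$ would be bounded by $z^{-2}\nu_{\lambda,r+q\tau_*}(\phi(1)^2)<\infty$. By (2.4), $\chi^N_\tau$ would then be bounded for some $\tau<\tau_*$, a contradiction.

Every Fourier coefficient of $\phi_N$ has variance at most $\chi^N_\tau$, which gives tightness in $H^{-2}$. The moments converge by Newman's inequality. ∎

## 3 Rigidity of the mass flow

In this section we prove Theorem 2.2. We rescale $r$ so that $q=1$, and we take $r$ large unless stated otherwise.

### 3.1 The flow equation and overview of the proof

Put $\operatorname{tr}U_{n+2}=\lim_j\int U_{n+2}(\cdot,u,v)P_j(u,v)\,du\,dv$. By (H4) and (2.2), this limit exists as a distribution, and
$$\partial_rU_n(X)=-\frac12\operatorname{tr}U_{n+2}(X)-\frac12\sum_{X_1\sqcup X_2=X}\int U(y,X_1)U(y,X_2)\,dy.\tag{3.1}$$

We first show that this hierarchy determines the cumulants up to an error $e^{-r^c}$. That does not yet determine the measures, because the torus contains $r^{3/2}$ correlation volumes and undoing the mass can amplify errors by a factor exponential in this number. We therefore compare the two families in boxes whose side is a power of $\log r$ times the correlation length. A screening estimate then joins the boxes.

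### 3.2 The two-point function

**Lemma 3.1.** *There is $s\asymp1$ such that $\hat{\mathsf G}_r(p)^{-1}-\hat{\mathsf G}_r(0)^{-1}\to s|p|^2$. If $s=1$, then $\|\mathsf G_r-\mathsf C_r\|_1\le r^{-10/9}$, where $\mathsf C_r=(r-\Delta)^{-1}$.*

*Proof.* By (3.1) and (2.2), $\partial_r\hat{\mathsf G}=-\hat{\mathsf G}^2+\hat Y$ with $|Y|\lesssim r^{-1/2}\mathsf G*\mathsf G$. Hence $\hat Y(p)=O(r^{-5/2})$ and $\hat Y(p)-\hat Y(0)=O(|p|^2r^{-7/2})$.

Put $\Gamma=1/\hat{\mathsf G}$. For $|p|^2\le cr$, Taylor expansion, (2.1) and cubic symmetry give $\Gamma\asymp r$ and
$$\Gamma(p)-\Gamma(0)=s_r|p|^2+O(|p|^4/r),\qquad0\le s_r\lesssim1.$$
Since $\partial_r\Gamma=1-\Gamma^2\hat Y$, we have $\Gamma(0)=r+O(\sqrt r)$ and
$$\partial_r(\Gamma(p)-\Gamma(0))=O(|p|^2r^{-3/2}).\tag{3.2}$$
So $s_r$ has a limit $s$, and $\delta:=\hat{\mathsf G}_r(p)-(r+s|p|^2)^{-1}$ is $O(r^{-3/2})$ in this range.

For larger $p$, integrate $|\partial_r\delta|\le(C|p|^{-2}+r^{-1})|\delta|+Cr^{-5/2}$ downwards from $|p|^2/c$. This gives $\delta=O(r^{-3/2})$ for all $p$. Taking $|p|^2$ to be a large multiple of $r$ and comparing with (2.1) shows that $s\gtrsim1$.

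If $s=1$, then $\|\mathsf G_r-\mathsf C_r\|_2^2\lesssim\sum_p(r^{-3/2}\wedge|p|^{-2})^2\lesssim r^{-3/4}$. Apply Cauchy–Schwarz on the ball of radius $Cr^{-1/2}\log r$, and (2.1) outside it. ∎

Replacing $(\phi,r)$ by $(\sqrt s\,\phi,r/s)$, we may assume that $s=q=1$.

### 3.3 Comparison of the cumulants

Put $W_2=\mathsf G_r-\mathsf C_r$ and $W_n=U_n$ for $n\ge4$. Let $-\Sigma_n$ be the right side of (3.1) with $U$ replaced by $W$. Then $\partial_rW_n=-\sum_i\mathsf C_r^{(i)}W_n-\Sigma_n$, where $\mathsf C_r^{(i)}$ acts on the $i$-th variable. Thus
$$W_n(r)=\Pi_{r,t}^{\otimes n}W_n(t)+\int_r^t\Pi_{r,s}^{\otimes n}\Sigma_n(s)\,ds,\qquad\Pi_{r,t}=1+(t-r)\mathsf C_r.\tag{3.3}$$

Call $g\ge0$ an *$r$-leg* if $r\|g\|_1\le1$ and $r^{1/4}\|g\|_2\le C_0:=4\sup_{r\ge1}r^{1/4}\|\mathsf C_r\|_2$. Since $x^{1/4}+(1-x)/4\le1$ on $[0,1]$, the operator $\Pi_{r,t}$ maps $t$-legs to $r$-legs.

For a translation-invariant kernel $U$ in $n\ge4$ variables, let $\|U\|_r$ be the least mass of a positive measure $\mathfrak m$ on $n$-tuples of $r$-legs such that
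$$|U|\le\int g_1\otimes\dots\otimes g_n\,d\mathfrak m.$$
The set of legs is weakly compact, so bounds in this norm pass to distributional limits. For $n=2$ put $\|U\|_r=r^2\|U\|_{L^1}$. If $\circ$ denotes contraction in one variable, then
$$\|\Pi_{r,t}^{\otimes n}U\|_r\le\|U\|_t,\qquad\|\operatorname{tr}U\|_r\le C_0^2r^{-1/2}\|U\|_r,\qquad\|U\circ U'\|_r\le r^{-2}\|U\|_r\|U'\|_r.$$
For the last bound, average the majorant of $U'$ over translations.

In terms of the dimensionless norm $[U]_r=r^{(n-6)/4}\|U\|_r/n!$, these bounds give
$$r[\Sigma_n]_r\lesssim n^2[W_{n+2}]_r+\sum_{n_1+n_2=n+2}n_1n_2[W_{n_1}]_r[W_{n_2}]_r.\tag{3.4}$$
By (2.2), $[W_n]_r\le C^nr^{-(n-2)/4}$ for $n\ge4$. With Lemma 3.1 and $\kappa=1/20$, we obtain
$$[W_n]_r\le r^{-\kappa n}\quad(n\ge2),\qquad r[\Sigma_4]_r\lesssim r^{-1/2-2\kappa}.\tag{3.5}$$
In particular $\|\Sigma_4\|_r$ is integrable at infinity. By (3.3) and (H3), $r^4U_4(1,1,1,1)$ converges to some $-6\lambda<0$. This proves the first part of Theorem 2.2.

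**Proposition 3.2.** *Let $\mu,\mu'$ be normalised with the same coupling. After a shift of the mass parameter of $\mu'$, the differences $D_n=U_n-U_n'$ satisfy*
$$[D_n]_r\le r^{-\kappa n/2}\exp(-r^{\kappa/3})$$
*for all large $r$ and all $n$.*

*Proof.* Put $e(r)=\sup_nr^{\kappa n/2}[D_n]_r$, so that $e(r)\le2r^{-\kappa}$. The version of (3.4) for differences, combined with (3.5), gives
$$r^{1+\kappa n/2}[\Sigma_n-\Sigma_n']_r\lesssim n^2r^{-\kappa}e(r).\tag{3.6}$$

*Polynomial decay.* Suppose that $e(r)\lesssim r^{-b}$ with $0<b<2$. By (3.5), the indices $n>4/\kappa$ contribute $O(r^{-2})$ to $e(r)$.

For $4\le n\le4/\kappa$, let $t\to\infty$ in the difference of the equations (3.3). The boundary term vanishes for $n\ge6$, because $\|W_n(t)\|_t\to0$. For $n=4$, (2.1) and (2.2) show that every fixed Fourier coefficient of $t^4U_4$ with total momentum zero tends to $-6\lambda$. So the two boundary terms cancel. By (3.6), these indices contribute $O(r^{-b-\kappa})$. For $n=4$ we use the better of (3.5) and (3.6), so that the integral converges.

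For $n=2$, put $\delta\Sigma=\Sigma_2-\Sigma_2'$ and $c_r=r^2\hat D_2(0)$. Then
$$|\partial_rc_r|\le r^2\|\delta\Sigma\|_{L^1}\lesssim r^{-b-2\kappa}.$$
The function $\tilde D=D_2-c_r\mathsf C_r*\mathsf C_r$ solves (3.3) with the even, mean-zero source $\tilde\Sigma=\delta\Sigma-r^2\widehat{\delta\Sigma}(0)\,\mathsf C_r*\mathsf C_r$. All these functions have exponential tails on the scale $r^{-1/2}$. Therefore $t^2\hat{\tilde D}_t(p)=O([D_2]_t\log^2t)+o(1)\to0$ for fixed $p$, and
$$\int|x|^2|\tilde\Sigma_s|\lesssim s^{-1}\log^2s\,\|\delta\Sigma_s\|_{L^1}+s^{-10}.$$
Since $\|\nabla^2\mathsf C_r*\mathsf C_r\|_{L^1}\lesssim1/r$, a second-order Taylor expansion gives
$$\|\Pi_{r,s}^2\tilde\Sigma_s\|_{L^1}\lesssim\frac sr\big(\log^2s\,\|\delta\Sigma_s\|_{L^1}+s^{-9}\big).$$
Hence $[\tilde D]_r\lesssim r^{-b-2\kappa}\log^2r$. Altogether,
$$e(r)\lesssim r^{-b-\kappa/2}+r^{-2}+r^{\kappa-1}|c_r|.$$

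As long as $b+2\kappa\le1$, this improves $b$ by $\kappa/2$. After finitely many steps $\partial_rc_r$ is integrable, so $c_r$ has a limit. Replacing $\mu_r'$ by $\mu'_{r+a}$ preserves the hypotheses and adds $a$ to this limit, because $r^2\partial_r\chi_r'\to-1$. Choose $a$ so that the limit is zero and repeat the argument. Now $|c_r|\lesssim r^{1-b-2\kappa}$ when $b+2\kappa>1$, and the iteration reaches $e(r)\lesssim r^{-2}$.

*Stretched exponential decay.* Let $\Theta=\sup_{r\ge R}r^2e(r)<\infty$. Now $\|D_n(t)\|_t\to0$ for every $n$. So (3.3) and (3.6) give, for $r\ge R$,
$$r^{2+\kappa n/2}[D_n]_r\le Cn^2R^{-\kappa}\Theta.$$
For $n\le n_0=R^{\kappa/3}$ and $R$ large, this is at most $\Theta/2$. For $n>n_0$, the left side is at most $2R^{2-\kappa n_0/2}$ by (3.5). Thus $\Theta\le2R^{2-\kappa n_0/2}$, which proves the claim at $r=R$. ∎

### 3.4 Screening of external fields

Fix a large mass $t$. For a step function $h$, put $\Phi(h)=\log\mu_t(e^{\phi(h)})$.

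**Lemma 3.3.** *Let $R\ge1$. If $h=h'$ within distance $Rt^{-1/2}$ of the support of a step function $f$, then*
$$|D\Phi(h)f-D\Phi(h')f|\lesssim t^{1/2}e^{-cR}\|f\|_1,$$
*uniformly in $h$ and $h'$.*

*Proof.* Let $m_r(k)$ be the mean of $\phi(1)$ under $\mu_r$ tilted by a constant field $k>0$. We first show that
$$m_t(k)\lesssim k^{1/3}.\tag{3.7}$$
Fix a small $\epsilon>0$. For $k\le\epsilon t^{3/2}$, use $m_t(k)\le\chi_tk$. Otherwise define $T>t$ by $k=\epsilon T^{3/2}$. By (2.2) the cumulant series converges, and
$$m_T(k)\le\frac kT\big(T\chi_T-c\epsilon^2+C\epsilon^4\big)\le(1-c')\frac kT.$$
By concavity, $m_T(k')\le(1-c')k'/T$ for all $k'\ge k$.

Hypothesis (H4) extends to exponentials by (H1), because $Q_j$ has bounded variance. With GHS it gives $-\partial_rm\le m\,\partial_km$. Integrating along a straight line, we get
$$m_t(k)\le m_T\big(k+(T-t)m_t(k)\big)\le(1-c')\big(k/T+m_t(k)\big).$$
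This proves (3.7).

Now work far along the scheme. Let $m(x)$ be $V^{1/4}\langle\sigma_x\rangle$ in the field $|h-h'|$, and let $\rho(x)$ be the distance from $\bar x$ to the support of this field. Let $M=\max\rho m$ be attained at $x$, and write $\rho=\rho(x)$. We claim that $M\lesssim1$. The function $m$ is bounded along the scheme. So if $M\ge1$, then $\rho$ is bounded below, and all masses and fields used below stay in compact sets.

Fix a large constant $A$ and put $T=A^2/\rho^2$. Let $J'$ equal $J_{T\vee t}$ inside the ball $B$ of radius $\rho/2$ around $\bar x$, and $J_t$ elsewhere. On $B$ we have $m\le\bar m:=2M/\rho$. Put $\delta J=J_t-J'$ and $u=2\bar m+C_1\sqrt T$. For $\theta\in[0,1]$, consider the couplings $J'+\theta\,\delta J$ with the additional lattice field $(1-\theta)V^{-1/4}u\,\delta J\mathbf 1$.

By Griffiths' inequalities, subadditivity in the field and (3.7), the rescaled magnetisation on $B$ is at most $\bar m+C(Tu)^{1/3}$. This is at most $u$ if $C_1$ is large. By GHS, the magnetisation is then non-increasing in $\theta$. Compare $\theta=1$ with $\theta=0$, and iterate the Simon–Lieb inequality for $J'$ inside $B$. This gives
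$$m(x)\le Ce^{-cA}\bar m+C(Tu)^{1/3}.$$
Hence $M\le Ce^{-cA}M+C(A^2M)^{1/3}+CA$, and the claim follows.

A further iteration of the Simon–Lieb inequality, now for $J_t$, gives $m\lesssim t^{1/2}e^{-cR}$ on the support of $f$. We conclude with (A.3). ∎

### 3.5 From cumulants to measures

Shift $\mu'$ as in Proposition 3.2. After moving the origin of $r$, it remains to prove that $\mu_0=\mu_0'$.

**Lemma 3.4.** *Fix $t$. There are convex combinations $\mathsf K$ of the $P_j$, with smallest index tending to infinity, such that $\mu_t$ tilted by $e^{t(\phi,\mathsf K\phi)/2}$ converges to $\mu_0$ in total variation. The same $\mathsf K$ can be used for $\mu'$.*

*Proof.* By Lebowitz's inequality and (H4), $Q_j-\mu_r(Q_j)$ converges weakly in $L^2(dr\,\mu_r(d\phi))$, $0\le r\le t$, to some $Q^{(r)}$. Moreover $\partial_r\mu_r=-\frac12Q^{(r)}\mu_r$. By Mazur's lemma, convex combinations $Q_{\mathsf K}=(\phi,\mathsf K\phi)$ converge strongly after centring, for both families at once.

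Let $\delta\le1/(16\chi_0)$. Consider a ferromagnetic vector whose covariance has operator norm at most $2\chi_0$ and bounded Hilbert–Schmidt norm. By Lemma A.1, its tilt by $e^{sQ_{\mathsf K}/2}$, $0\le s\le\delta$, has a density bounded in $L^2$, and both norms at most double.

Differentiate in $s$ the tilt of $\mu_{r+s}$ by $e^{sQ_{\mathsf K}/2}$. The derivative has total variation at most a constant times
$$\|Q_{\mathsf K}-\mu_{r+s}(Q_{\mathsf K})-Q^{(r+s)}\|_{L^2(\mu_{r+s})}.$$
So the tilt of $\mu_{r+\delta}$ by $e^{\delta Q_{\mathsf K}/2}$ converges to $\mu_r$.

Repeat this finitely many times, starting from $t$. The $L^2$ bounds ensure that each tilt preserves convergence in total variation. After each step, this convergence and Lebowitz's fourth moment bound bring the operator norm back to at most $\chi_0+o(1)$. ∎

From now on $t\to\infty$. We choose $\mathsf K=\mathsf K(t)$ so that the errors in Lemma 3.4 tend to zero and only indices with $2^j\ge t^3$ occur. Let $\gamma$ be the centred Gaussian measure with covariance $t\mathsf K$. Put $R=\log^2t$, and divide the torus into dyadic *cells* of side $\asymp t^{-1/2}$. The restrictions of $h\sim\gamma$ to different cells are independent. The symbol $\mathcal L$ denotes a power of $\log t$, which may change from line to line.

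We need one Gaussian estimate. Let $B$ be a union of cells, let $P=P_j$ lie between the cell scale and the scales of $\mathsf K$, and put $\mathsf K_1=1_B(\mathsf K-P)$. If $\phi,\tilde\phi$ are independent and satisfy (H1), then
$$\mathbb E\,e^{s(\phi,\mathsf K_1\tilde\phi)}\le2\qquad\text{whenever }s^22^{-j}|B|\le c.\tag{3.8}$$
Indeed, apply (H1) to $\phi$, linearise the resulting square by a Gaussian integral, and apply (H1) to $\tilde\phi$. This bounds the left side by $\det(1-Cs^2M^2)^{-1/2}$, where $M=\mathsf C_1^{1/2}\mathsf K_1\mathsf C_1^{1/2}$. Since $0\le\mathsf K_1\le1_B(1-P)$, Neumann bracketing gives $\|M\|_{HS}^2\lesssim2^{-4j}\cdot2^{3j}|B|$.

**Lemma 3.5.** *Let $B$ be a cube made of cells, of side $\asymp Rt^{-1/2}$, and put $\Psi=\Phi-\Phi'$. There is a constant $c_B$ such that, for every $A$ and all large $t$,*
$$\gamma\big(|\Psi(h1_B)-c_B|>t^{-3}\big)\le e^{-\log^At}.$$

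*Proof.* A function supported in $B$ has at most half of its $L^2$ mass in the modes $|p|\le c\sqrt t/R$. By Lemma 3.1, $t\|1_B\mathsf G_t1_B\|\le1-5\delta$ with $\delta=cR^{-2}$.

Choose $2^j\asymp t^{1/2}R^8$. Split $h1_B=h_0+h_1$ into independent parts with covariances $t1_BP$ and $t\mathsf K_1$. The first has rank at most $\mathcal L$, so we may fix $h_0$ with $\|h_0\|_2^2\le\mathcal Lt$. Put
$$Z=\exp\Big(\Phi(h_0+h_1)-\frac t2\mu_t\big((\phi,\mathsf K_1\phi)\big)\Big),$$
and define $Z'$ in the same way. Gaussian integration gives $\mathbb E_{h_1}(Z-Z')^2=\mathcal E(1)$, where
$$\mathcal E(\zeta)=(\mu_t\otimes\mu_t-2\mu_t\otimes\mu_t'+\mu_t'\otimes\mu_t')(e^{\zeta X}),$$
$$X=\phi(h_0)+\tilde\phi(h_0)+\frac t2{:}(\phi,\mathsf K_1\phi){:}+\frac t2{:}(\tilde\phi,\mathsf K_1\tilde\phi){:}+t(\phi,\mathsf K_1\tilde\phi).$$
The colons mean that each square is centred under its own measure.

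*A bound in a strip.* We have $t{:}(\phi,\mathsf K_1\phi){:}\le t{:}(\phi,1_B\mathsf K\phi){:}+\mathcal L$. Apply Hölder's inequality with exponent $1+\delta$ on the squares and exponents of order $1/\delta$ on the other terms. These are controlled by Lemma A.1, Newman's inequality and (3.8), respectively. So $e^{(1+\delta)X}$ has expectation at most $e^{\mathcal L}$ under each product measure. Hence $|\mathcal E(\zeta)|\le e^{\mathcal L}$ for $0\le\operatorname{Re}\zeta\le1+\delta$.

*Moments.* Expand a moment of $X$ into cumulants. The centring removes the blocks that consist of the two fields of a single square. Bound $|\mathsf K_1|$ by $1_B(\mathsf K+P)$, and bound each $U_m$, $m\ge4$, by its majorant averaged over translations.

Each diagram then splits into chains and cycles of kernels $\mathsf G_t$, and every cycle contains at least two of them. Up to a factor $\mathcal L$ per field, the diagram is bounded by a product over its blocks of
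$$t|B|^{1/2}\|\mathsf G_t\|_2\le\mathcal L\quad(m=2),\qquad t^{m/2}|B|(C_0t^{-1/4})^m\|U_m\|_t\le\mathcal L\,C_0^mm!\,[U_m]_t\quad(m\ge4).$$
For every $s>0$, the sum over partitions of $n$ fields is at most
$$n!\,s^{-n}\exp\Big(\mathcal Ls^2+\mathcal L\sum_{m\ge4}(C_0st^{-\kappa/2})^m\Big).$$
Taking $s^2=n/\mathcal L$ gives $|\mathbb EX^i|\le(\mathcal Li)^i$ for $i\le t^{\kappa/3}$.

Now replace one block at a time by $D_m$ and use Proposition 3.2. For $m=2$ use $\|D_2\|_{L^2}\lesssim\|D_2\|_{L^1}^{1/4}$, which follows from (2.1). The moments under the three product measures therefore differ by at most $(\mathcal Li)^i\exp(-t^{\kappa/3}/4)$. Taylor's formula, at an even order close to $t^{\kappa/3}$, gives $|\mathcal E|\le\exp(-ct^{\kappa/3})$ on the segment $|\zeta|\le1/\mathcal L$ of the imaginary axis.

Seen from $\zeta=1$, this segment has harmonic measure at least $1/\mathcal L$ in the strip. The two-constants theorem gives $\mathcal E(1)\le\exp(-t^{\kappa/6})$.

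*A lower bound on $Z$.* The function $h\mapsto\Phi(h1_B)$ is even. By (A.3), its Hessian in standard Gaussian coordinates has Hilbert–Schmidt norm at most $t\|1_B\mathsf G_t1_B\|_{HS}\le\mathcal L$. Two applications of the Gaussian $L^p$ Poincaré inequality give
$$\|\log Z-\mathbb E\log Z\|_{L^p(\gamma)}\le p\mathcal L.$$
Also $\mathbb E_{h_1}Z\ge1$ by Jensen's inequality, and $\mathbb E_{h_1}Z^2\le e^{\mathcal L}$. So $\gamma(Z\ge1/2)\ge e^{-\mathcal L}$, and hence $\mathbb E\log Z\ge-\mathcal L$. It follows that $Z\ge e^{-\mathcal L}$ outside a set of measure $\exp(-\log^{A+1}t)$. Chebyshev's inequality for $Z-Z'$ completes the proof. ∎

*End of the proof of Theorem 2.2.* Let $\mathsf P$ be the law of $h=t\mathsf K\phi+\xi$, where $\phi\sim\mu_0$ and $\xi\sim\gamma$ are independent. Define $\mathsf P'$ in the same way. By Lemma 3.4, these laws are within $o(1)$ in total variation of the probability measures proportional to $e^\Phi\gamma$ and $e^{\Phi'}\gamma$.

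Restrict $\phi$ to the event $t\|1_BP\phi\|_2^2\le M$. By (3.8), the resulting density of $h1_B$ with respect to $\gamma$ has second moment at most
$$e^M\,\mathbb E\,e^{t(\phi,\mathsf K_1\tilde\phi)}\le2e^M.\tag{3.9}$$
For the cubes of Lemma 3.5 we can take $M=\mathcal L$, and by (H1) the discarded event has probability at most $t^{-3}$. For $B=\mathbb T^3$ we take $2^j\asymp t^2$ and $M=t^4$, and the discarded event has probability $o(1)$.

Take independent fields $h,h'$ and number the $O(t^{3/2})$ cells. Let $h^i$ equal $h$ on the first $i$ cells and $h'$ on the others. Let $B_i$ be a cube as in Lemma 3.5, centred at the $i$-th cell. Write
$$\Psi(h^i)-\Psi(h^{i-1})=\big[\Psi(h^i1_{B_i})-\Psi(h^{i-1}1_{B_i})\big]+e_i.$$

Under $\gamma\otimes\gamma$, the bracket exceeds $2t^{-3}$ in absolute value with probability at most $2e^{-\log^At}$. This event depends only on the fields in $B_i$.

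Given the other cells, $e_i$ is the difference of two independent values of a function of the field in the $i$-th cell. By Lemma 3.3, this function is $Ct^{1/2}e^{-cR}$-Lipschitz in $L^2$. So $|e_i|>t^{-3}$ has probability at most $\exp(-e^{cR})$ under $\gamma\otimes\gamma$.

Transfer the first bound with the local form of (3.9), taking $A$ large, and the second with the global form. Summing over $i$ gives $\Psi(h)-\Psi(h')\to0$ in $\mathsf P\otimes\mathsf P'$-probability. Thus $\Psi$ concentrates at the same constant under both laws. Up to an additive constant, $\Psi$ is the log-likelihood ratio of the measures proportional to $e^\Phi\gamma$ and $e^{\Phi'}\gamma$. Hence $\|\mathsf P-\mathsf P'\|_{TV}\to0$.

Finally, $h(f)/t\to\phi(f)$ in probability for smooth $f$. Therefore $\mu_0=\mu_0'$. ∎

## 4 Convergence of the energy and a-priori bounds

We return to the model of Assumption 1, where $V\asymp L^4$.

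### 4.1 A-priori bounds

Write $G(x)=\langle\sigma_0\sigma_x\rangle_\beta$ and $\mathcal X=\sum_xG(x)$, and let $\mathsf A$ be the adjacency matrix. Throughout this subsection we assume that $\mathcal X\lesssim L^2$.

The infrared bound gives $\hat G(p)\lesssim\mathcal X\wedge|p|^{-2}$. Sum separately over the modes with zero and non-zero transverse momentum. Since $d\ge5$, this gives $\sum_xG(x)^2\lesssim1$. The infrared bound and $G(0)=1$ also give $\beta\lesssim1$. By the Lebowitz and Aizenman–Graham inequalities,
$$\partial_\beta G\le G*\mathsf AG,\qquad\partial_\beta\mathcal X\asymp\mathcal X^2\ \text{ when }\mathcal X\ge C.\tag{4.1}$$

**Lemma 4.1.** *There is a Simon–Lieb set contained in $\{|x_1|,|x_2|,|x_3|\le C\sqrt{\mathcal X}\}$. If $\mathcal X\ge C$, the fourth cumulant of $\sum_x\sigma_x$ is at most $-cV\mathcal X^4$.*

*Proof.* Put $Y=\sum_{j\in\mathbb Z_L}(1+|j|)G(je_1)$ and $n=\lceil C\sqrt{Y\mathcal X}\rceil$. Suppose first that $n\le L/4$.

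Let $\vartheta$ be the reflection $x_1\mapsto2n-x_1$. It fixes a pair of hyperplanes $H$, both at distance at least $n$ from $0$. As in [DP], fold a sourceless current onto the half of the torus that contains $0$. Let $\mathcal S$ be the set of sites of this half that are not connected to $H$ in the folded current. Switching along a path to $H$ gives
$$\mathbf P^\emptyset[y\notin\mathcal S]=G(y,\vartheta y),\qquad G(0,x)\mathbf P^{0x}[x\in\mathcal S]=G(0,x)-G(0,\vartheta x).$$
Conditioning on $\mathcal S$, we get
$$\mathbf E^\emptyset\big[1_{0,x\in\mathcal S,\,y\notin\mathcal S}\,G^{\mathcal S}(0,x)\big]=G(0,x)\mathbf P^{0x}[x\in\mathcal S,\,y\notin\mathcal S]\le\big(G(0,x)-G(0,\vartheta x)\big)G(y,\vartheta y).$$
For the inequality, condition on the folded cluster of $x$. What remains is a sourceless current on a symmetric subgraph, and Griffiths' inequality applies.

Sum over neighbouring $x,y$. The plane sums $g(j)=\sum_{x_1=j}G(x)$ are convex on $[0,L]$, so their increments are $O(\mathcal X/j^2)$ at distance $j$ from $0$. A plane at distance $j\le n/2$ from $H$ thus contributes $O(j\mathcal Xn^{-2}G((2j-2)e_1))$. By monotonicity along the axis, the other planes contribute $O(\mathcal XY/n^2)$ in total, and $\mathbf P^\emptyset[0\in\mathcal S]\ge1/2$.

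So some value $S\ni0$ of $\mathcal S$ has $\varphi(S)\le C'\mathcal XY/n^2\le1/12$. Since $\varphi(S\cap S')\le\varphi(S)+\varphi(S')$, intersecting six images of $S$ gives a Simon–Lieb set of radius at most $n$ in the long directions. If $n>L/4$, take $S=\Lambda$ instead.

It remains to show that $Y\lesssim1$. Iterating (A.2) gives $G\le\Theta*G^S$, where $\Theta\ge0$ has mass at most $2$ and first moment $O(n)$ in the long directions. Insert this twice in (4.1), and use $G^S\le G1_S$. We obtain
$$\partial_\beta Y\lesssim n\sup_x\sum_j(G*\mathsf AG)(x+je_1)\lesssim n\frac LV\sum_{p:\,p_1=0}\hat G(p)^2\lesssim\sqrt{Y\mathcal X}\,\big(\mathcal X^{1/4}+\mathcal X/L\big).$$
At $\beta=0$ we have $Y=1$. By (4.1),
$$\sqrt Y\lesssim1+\int_1^{CL^2}\big(x^{-5/4}+L^{-1}x^{-1/2}\big)\,dx\lesssim1.$$

The last assertion is a second moment bound of the kind found in [AF, LPS]. Give each pair of backbones, with arbitrary endpoints, the weight $\varrho(\omega)\varrho(\omega')$. Let $I$ be their number of common sites. We have $\beta\partial_\beta\varrho(\omega)\le|\omega|\varrho(\omega)$. So, by (4.1), the backbones through a given site have total weight at least $c\mathcal X^2$. Thus the weighted sum of $I$ is at least $cV\mathcal X^4$. By (A.7), the weighted sum of $I^2$ is at most $\sum_{u,v}(2\mathcal X^2G(u,v))^2\lesssim V\mathcal X^4$. We conclude by Cauchy–Schwarz and (A.8). ∎

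Let $B_\ell(v)$ be the lattice box of radius $\ell$ around $v$.

**Lemma 4.2.** *Suppose that $\mathcal X\asymp L^2$.*

(i) *For each $\epsilon>0$ there are $\ell$ and $C_\epsilon$ such that, for large $N$ and every $k:\Lambda\to[0,1]$,*
$$\sum_{x\notin B_\ell(0)}G(x)^2k(x)\le\epsilon+C_\epsilon V^{-1}\sum_xk(x).$$

(ii) $V^{-1/2}\sum_x|G(x+v)-G(x)|\lesssim|\bar v|+o(1)$.

(iii) *For fixed small $\rho>0$ and large $N$, $\sum_{|\bar x|\le\rho}G(x)\gtrsim\rho^2V^{1/2}$.*

*Proof.* (i) Choose $b$ such that $\mathcal X(b)=M$, a large constant. By (4.1), $G\le G_b+I$ with
$$|\hat I(p)|\lesssim L^2\wedge|p|^{-2}\wedge M^{-1}|p|^{-4}.$$
The modes $|p|\le M/L$ contribute at most $C_MV^{-1/2}$ to $I$ pointwise. The contribution of the other modes is small in $\ell^2$ when $M$ is large. Finally, coordinate monotonicity gives $G_b(x)\le M/|x|_\infty$, so $\sum_{x\notin B_\ell(0)}G_b(x)^2\le M^2/\ell$.

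(ii) By coordinate monotonicity, $\sum_x|G(x+e_i)-G(x)|$ is twice the oscillation of the plane sums in direction $i$. By the infrared bound this is $O(L)$ for $i\le3$ and $O(N)$ for $i>3$. Now use $N^2=o(V^{1/2})$.

(iii) Choose $b$ with $\mathcal X(b)=c\rho^2L^2$, and take the set $S$ of Lemma 4.1 at $b$. Then (A.2) gives $\mathcal X(b)\le2\sum_{x\in S}G(x)$. ∎

### 4.2 Convergence of the energy

We now show that the microscopic energy acts on the limit as a multiple of $\int\phi^2$.

Fix $\tau\ge\tau_0$, a continuous $f>0$ on $\mathbb T^3$, and a small $s\ge0$. Tilt the model at parameter $\tau$ by $e^{s\phi(f)^2/2}$. This adds couplings of size $O(V^{-3/2})$ between all pairs of sites, which we call *long edges*.

Let $J,G$ be the couplings and the two-point function of the tilted model, and let $J^\circ,G^\circ$ be those of the untilted model at $\tau_0$. Lebowitz's inequality gives $|G-G^\circ|\le CV^{-1/2}$. The function $\bar G=G^\circ+CV^{-1/2}$ satisfies Lemma 4.2(i), as well as $\|\bar G\|_2\lesssim1$ and $J\bar G\lesssim\bar G$.

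Put $\eta_y=V^{-1/2}f(\bar y)$. For a set $D$ of deleted sites, define
$$\psi_D(v)=\sum_yG_D(v,y)\eta_y,\qquad\mathbb Q_D^v=\sum_y\eta_yG_D(v,y)\,\mathbf P_D^{vy}\otimes\mathbf P_D^\emptyset.$$
We omit $D$ when it is empty. The measure $\mathbb Q^v_D$ has mass $\psi_D(v)\lesssim1$. By (A.4)–(A.6),
$$\langle\phi(f)^2;\sigma_u\sigma_v\rangle=2V^{-1/2}T(u,v),\qquad T(u,v):=\mathbb Q^u[\psi_{\mathcal C_u}(v)],$$
$$\mathbb Q^u[z\in\mathcal C_u]\lesssim G(u,z),\qquad\mathbb Q^u[z,b\in\mathcal C_u]\lesssim(G(u,z)+G(u,b))G(z,b),\tag{4.2}$$
$$0\le\psi_D(w)-\psi_{D'}(w)\lesssim\sum_{z\in D'\setminus D}G(w,z)\qquad(D\subset D').\tag{4.3}$$

The function $\psi(v)$ depends only on $\bar v$, and it is equicontinuous in $N$. Indeed, expand the tilt in powers of $s$. A small translate of $f$ lies between $(1-\epsilon)f$ and $(1+\epsilon)f$, so Griffiths' and Newman's inequalities apply term by term.

**Proposition 4.3.** *Fix $\epsilon>0$ and finitely many triples $(\tau,f,s)$. There are $\delta>0$, $\ell'<\infty$ and a bounded sequence $q_N$ such that, for large $N$ and each triple,*
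$$\Big|\sum_{v\sim u}T(u,v)-q_NT(u,w)\Big|\le\epsilon\qquad\text{whenever }|\bar w-\bar u|\le\delta,\ w\notin B_{\ell'}(u).$$

*Proof.* The sign $\approx$ means that the $\limsup$ in $N$ of the difference can be made arbitrarily small, uniformly in the sites, by the stated choice of parameters. For functions of $\mathcal C_u$, the difference is measured in $L^1(\mathbb Q^u)$.

*Step 1: a one-sided mean value inequality.* Fix a small $\rho$. Put $n=\lceil1/\rho\rceil$ and $\rho_i=2^{-i}\rho$ for $1\le i\le n$. Let $a_i\ge0$ be a smooth bump function of $\bar w/\rho_i$, supported in $|\bar w|\le2\rho_i$ and normalised by $\sum_wG^\circ(w)a_i(w)=1$.

By Lemma 4.2(iii), $a_i\lesssim\rho_i^{-2}V^{-1/2}$. By the infrared bound, $G^\circ*a_i$ is bounded and has Lipschitz constant $O(1/\rho_i)$ in $\bar w$. The same bound shows that the rescaled transverse average of $G^\circ$ has squared $L^2$ norm $O(\rho_i)$ on each ball of radius $2\rho_i$. Therefore
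$$\sum_wa_i(w)G^\circ(w)(G^\circ*a_j)(w)=1_{i>j}+O(2^{-|i-j|}).$$

Put $a(w)=n^{-1}\sum_ia_i(w-v)$, and define
$$\mathcal A_vg=2\sum_wa(w)G(v,w)g(w)-2\sum_{w,w'}a(w)a(w')G(v,w)G(w,w')g(w').$$
This signed kernel has mass $1+O(\rho)$ and bounded total variation, and it is supported in $|\bar w-\bar v|\le\rho$. Hence $\mathcal A_v\psi\approx\psi(v)$ for small $\rho$. We also put
$$k(z)=\sum_w\bar G(z,w)a(w),\qquad H(z,b)=\sum_w\bar G(z,w)a(w)\bar G(w,b).$$
Then $k\lesssim1$, $\sum_zk(z)\lesssim\rho V$ and $\max H\le C_\rho V^{-1/2}$.

Let $J'\le J$ agree with $J$ on the edges that do not touch a set $D$. Let $g=G_{J'}(\cdot,y)$ and $\mathcal N=\sum_wa(w)1_{w\in\mathcal C_v}$. Expanding the square and using (A.4) and (A.6), we get
$$0\le g(v)\,\mathbf E_{J'}^{vy,\emptyset}(\mathcal N-1)^2\le g(v)-\mathcal A_vg+2\sum_{z\in D}\sum_wG(v,z)G(z,w)a(w)g(w).\tag{4.4}$$
The right side is linear in $g$, so (4.4) extends to positive mixtures of such functions.

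*Step 2: equality.* Let $D=\mathcal C_u\setminus B_\ell(v)$. We claim that, for large $\ell$ and small $\rho$,
$$\psi_D(v)\approx\mathcal A_v\psi_D,\qquad\mathbb Q_D^v[(\mathcal N-1)^2]\approx0.\tag{4.5}$$
We apply (4.4) to both $\psi_D$ and $\psi-\psi_D$. Their sum $\psi$ satisfies the mean value identity, so neither inequality can have much slack. It thus suffices to bound the two error terms. Note that
$$\omega^2:=\sum_{z\notin B_\ell(v)}\bar G(v,z)^2k(z)\approx0$$
by Lemma 4.2(i).

For $\psi_D$, the error in (4.4) is at most $C\sum_{z\in D}\bar G(v,z)k(z)$. By (4.2) and Cauchy–Schwarz, its $\mathbb Q^u$-integral is $O(\omega)$.

For $\psi-\psi_D$, multiply the couplings touching $D$ by $\theta\in[0,1]$. By (A.5),
$$\psi-\psi_D=\eta1_D+\int_0^1d\theta\sum_{(b,c):\,\{b,c\}\cap D\ne\emptyset}J_{bc}\,\mathbb Q_\theta^c\big[G_{\theta,\mathcal C_c}(\cdot,b)\big].$$
The first term is $O(V^{-1/2})$. The second is a positive mixture of functions to which (4.4) applies, with the set $D\cup\mathcal C_c$. Using $J\bar G\lesssim\bar G$, the total error is at most a constant times
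$$\sum_{b\in D}\sum_z\big(1_{z\in D}+\bar G(b,z)\big)\bar G(v,z)H(z,b).$$
By (4.2), its $\mathbb Q^u$-integral is at most a constant times
$$\sum_{z,b}\bar G(v,z)\,H(z,b)\bar G(z,b)\,\big(\bar G(u,b)+\bar G(u,z)1_{z\notin B_\ell(v)}\big).$$
The symmetric kernel $H(z,b)\bar G(z,b)$ has row sums $O(k(z))$. So the terms with $z\notin B_\ell(v)$ contribute $O(\omega)$, by Cauchy–Schwarz. The other terms contribute $O(|B_\ell|\max H)\to0$. This proves (4.5).

*Step 3: continuity.* By (4.3) and the bound on $H$, we have $\mathcal A_v(\psi_D-\psi_{\mathcal C_u})\to0$. By Lemma 4.2(ii), $\mathcal A_v-\mathcal A_w$ has total variation $O(\rho)$ when $|\bar v-\bar w|\le\delta(\rho)$. Apply (4.5) at $v$ and at $w$.

By (4.2) and Lemma 4.2(i), the event that $\mathcal C_u$ meets $B_\ell(w)$ has small measure if $w\notin B_{\ell'}(u)$ with $\ell'$ large. Hence
$$\psi_{\mathcal C_u\setminus B_\ell(v)}(v)\approx\psi_{\mathcal C_u}(w)\qquad\text{if }|\bar v-\bar w|\le\delta,\ w\notin B_{\ell'}(u).\tag{4.6}$$
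Here $\ell$ is large, $\delta$ is small, and $\ell'$ is large depending on $\ell$.

*Step 4: local events.* Fix $\ell_0$. Let $F$ be a function of the set of open nearest-neighbour edges in $B_{\ell_0+2}(v)$, and let $K\subset B_{\ell_0+1}(v)$. Keep $D=\mathcal C_u\setminus B_\ell(v)$. We claim that
$$\mathbb Q_D^v[F]\approx c_N(F)\psi_D(v),\qquad\psi_{D\cup K}(v)\approx c_N'(K)\psi_D(v),\tag{4.7}$$
for large $\ell$ and small $\rho\le\delta$. The coefficients are bounded, translation invariant, and the same for all triples.

By inclusion–exclusion, we may take $F$ to be the indicator that both currents vanish on an edge set $I$. Put $O=\exp(-\sum_{bc\in I}J_{bc}\sigma_b\sigma_c)$. By (4.5) and the switching lemma,
$$\mathbb Q_D^v[F]\approx\mathbb Q_D^v[F\mathcal N]=\sum_{w,y}a(w)\eta_y\langle\sigma_v\sigma_wO\rangle_D\langle\sigma_w\sigma_yO\rangle_D.$$
By (A.1), we may replace the last factor by $G_D(w,y)\langle O\rangle_D$, at a total cost $O(H(v,v))$. By (4.3) and (4.6), we may then replace $\psi_D(w)$ by $\psi_D(v)$. The boundedly many sites $w\in B_{\ell'}(u)$ have vanishing weight. The coefficient of $\psi_D(v)$ is now
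$$\langle O\rangle_D\sum_wa(w)\langle\sigma_v\sigma_wO\rangle_D.$$

By (A.1), a change $\delta J$ of the couplings changes each of these two factors by at most
$$C\sum_{b,c}|\delta J_{bc}|\,\bar G(v,b)\big(\bar G(v,c)+k(c)\big).$$
Restoring $D$ costs $O(\omega+\sup_{z\notin B_\ell(v)}\bar G(v,z))$ in $L^1(\mathbb Q^u)$. Passing from $J$ to $J^\circ$ costs $O(\sqrt\rho)+o(1)$, because $|J-J^\circ|$ has row sums $O(V^{-1/2})$. This proves the first claim, with $c_N(F)$ computed from $J^\circ$.

For the second claim, put $c_N'(K)=0$ if $v\in K$. Otherwise let $I$ consist of the nearest-neighbour edges touching $K$. Then $\psi_{D\cup K}(v)=\mathbb Q_D^v[F]/\langle O\rangle_D^2+O(V^{-1/2})$, where the error accounts for the long edges at $K$.

*Step 5: conclusion.* Let $v\sim u$. Let $K$ be the cluster of $u$ formed by the nearest-neighbour edges inside $B_{\ell_0}(u)$. By (4.3),
$$0\le\mathbb Q^u[\psi_{D\cup K}(v)]-T(u,v)\lesssim\sum_{z\in B_\ell(v)}G(v,z)\,\mathbb Q^u[z\in\mathcal C_u\setminus K].$$
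By Lemma 4.2(i), the sites $z$ outside a large fixed box contribute little, whatever the fixed value of $\ell$.

For the remaining $z$, switch so that one current has sources $u,z$. It must use a long edge at $B_{\ell_0}(u)$, or connect $u$ to $B_{\ell_0+1}(u)\setminus B_{\ell_0}(u)$. Hence
$$\mathbb Q^u[z\in\mathcal C_u\setminus K]\lesssim o(1)+\sum_{b\in B_{\ell_0+1}(u)\setminus B_{\ell_0}(u)}G(u,b)G(b,z).$$
This is small for large $\ell_0$, again by Lemma 4.2(i).

Fix such an $\ell_0$, and then choose the other parameters. Since $K$ takes finitely many values, (4.6) and (4.7) give
$$T(u,v)\approx\mathbb Q^u[c_N'(K)\psi_{\mathcal C_u}(w)]=\mathbb Q^w\big[\mathbb Q^u_{\mathcal C_w}[c_N'(K)]\big]\approx c_N(c_N')\,T(u,w).$$
The equality exchanges the order of conditioning on two disjoint clusters. The last step is (4.7) with $(w,u)$ in place of $(u,v)$. It also uses that $\mathcal C_w$ rarely meets $B_\ell(u)$. Summing over $v\sim u$ finishes the proof. ∎

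*Proof of Proposition 2.3.* Put $\mathcal H=V^{-1/2}\sum_u\sum_{v\sim u}\sigma_u\sigma_v$, so that $\partial_\tau\langle F\rangle=-\frac12\langle F;\mathcal H\rangle$. By Lebowitz's inequality, $\mathcal H$ and $Q_j$ have bounded variance. So the moments are equicontinuous in $\tau$, and along a subsequence the laws converge for all $\tau\ge\tau_0$.

Gaussian domination, together with Newman's inequality for the zero mode, gives (H1). Hypotheses (H2) and (H3) follow from (4.1) and Lemma 4.1.

Average the bound of Proposition 4.3 over $u$, and over $w$ in the dyadic cube of $u$. For large $j$ and then large $N$, this gives, in the tilted model,
$$|\langle\phi(f)^2;\mathcal H-q_NQ_j\rangle|\lesssim\epsilon.\tag{4.8}$$

Always include the triple $(\tau_1,1,0)$, with $\tau_1$ large and fixed. For this triple, $\langle\phi(1)^2;\mathcal H\rangle\asymp\tau_1^{-2}$ by (4.1). Also $\lim_N\langle\phi(1)^2;Q_j\rangle\asymp\tau_1^{-2}$ uniformly in $j$, since by (2.2) the fourth cumulant contributes only $O(\tau_1^{-5/2})$. Pass to a subsequence along which the first quantity converges. By (4.8), the second converges as $j\to\infty$, and $q_N$ may be replaced by the ratio $q\asymp1$ of the two limits.

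Integrate (4.8) in $s$. In the untilted model, it follows that
$$\lim_j\limsup_N\big|\langle e^{s\phi(f)^2/2};\mathcal H-qQ_j\rangle\big|=0$$
for small $s\ge0$. These covariances are analytic and uniformly bounded near $s=0$. By Vitali's theorem, the same limit holds for each power $\phi(f)^{2n}$. Polarisation and spin-flip symmetry extend it to all polynomials. This is (H4). ∎

### 4.3 The lattice $\phi^4$ model

*Proof of Proposition 2.4.* Take $L=1/\varepsilon$, and replace each site of (1.1) by a block $F$ of spins with near-critical mean-field coupling [SG]. If $|F|$ grows fast enough, this is a scheme converging to $\nu_{\lambda,r_*+r}$. Here $z=(3\lambda)^{-1/4}$, and $\mathsf A=z^2/|F|$ within blocks. The total coupling of a spin to a neighbouring block is $z^2\varepsilon^{-2}V^{-1/2}\to0$. Below, $\mathsf G$ and $\chi$ refer to the lattice measure (1.1).

Gaussian domination gives (H1). The Aizenman–Graham and Lebowitz inequalities give $-\partial_r\chi\asymp\chi^2$. The couplings between blocks make a vanishing contribution to the former as $|F|\to\infty$.

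Apply the reflection argument of Lemma 4.1 to the blocks, with $Y=1+\varepsilon^2\sum_j|j|\mathsf G(j\varepsilon e_1)$. Put the hyperplane at macroscopic distance $\rho\ge2\varepsilon$. The edges ending in $H$ contribute $O(\chi/\rho^2)$, and the others contribute $O(Y\chi/\rho^2)$. This gives a Simon–Lieb set of radius $C(\sqrt{Y\chi}+\varepsilon)$. As before,
$$-\partial_rY\lesssim(\sqrt{Y\chi}+\varepsilon)(\chi\wedge\varepsilon^{-2}\chi^2).$$
Integrating from $r=\infty$, where $Y=1$, gives $Y\lesssim1$. This proves (H2).

Steps 1–3 of Proposition 4.3 apply with $B_\ell(v)=\{v\}$. Indeed, off the diagonal the two-point function of the spins is asymptotic to $z^{-2}V^{-1/2}\mathsf G$. The functions $\mathsf G$ are precompact in $L^2$ by the infrared bound. This gives Lemma 4.2(i), and it gives (ii) with a uniform modulus of continuity in place of $|\bar v|$, which suffices. Part (iii) follows from (H2).

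Now (4.6) says that $T(u,v)\approx T(u,w)$ for $v,w\ne u$ with $|\bar v-\bar w|\le\delta$. Take $v$ in the block of $u$ and argue as in the proof of Proposition 2.3. This gives (H4) with $q=1$.

It remains to check (2.3), which implies (H3). The lattice cumulants satisfy (3.1) and (2.2), and $\|\mathsf G\|_2^2\lesssim r^{-1/2}\wedge\varepsilon^{-3}r^{-2}$. Hence
$$\big|\partial_r\big(\chi^{-4}U_4(1,1,1,1)\big)\big|\lesssim r^{-1}\|\mathsf G\|_2^2,\qquad|\partial_r(\Gamma(p)-\Gamma(0))|\lesssim|p|^2(r^{-1}+\varepsilon^2)\|\mathsf G\|_2^2,$$
the second bound being obtained as in (3.2). For fixed $p$, both right sides have integral $O(r^{-1/2}+\varepsilon)$ over $[r,\infty)$. For fixed $\varepsilon$, Laplace's method shows that as $r\to\infty$ the two quantities tend to $-6\lambda$ and to the symbol of the lattice Laplacian. Let $\varepsilon\to0$ and then $r\to\infty$, and use $r\chi_r\to1$. ∎

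## Appendix A. Correlation inequalities and random currents

### A.1 Notation and basic inequalities

We write $a\lesssim b$ if $a\le Cb$, with $C$ independent of the running variables, and $a\asymp b$ if also $b\lesssim a$. In this appendix the Ising model lives on a finite set, with couplings $J\ge0$ of bounded row sums, and $G(x,y)=\langle\sigma_x\sigma_y\rangle$. We write $G^S$ for the two-point function of the model restricted to $S$, and $G_D$ for that of the model with $D$ deleted. Both vanish when an argument has been removed.

**Classical inequalities.** We use the Griffiths, FKG, GHS and Lebowitz inequalities [FFS]. By GHS, the magnetisation is subadditive in non-negative fields. The finite energy property of the random-cluster representation gives $JG\lesssim G$.

Newman's inequality [N] is $\langle\sigma_b\sigma_A\rangle\le\sum_{x\in A}G(b,x)\langle\sigma_{A\setminus x}\rangle$. It bounds all correlations by the corresponding Gaussian ones, and it implies
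$$0\le\langle\sigma_A;\sigma_b\sigma_c\rangle\le\sum_{x\ne y\in A}G(b,x)G(c,y)\langle\sigma_{A\setminus\{x,y\}}\rangle.\tag{A.1}$$

**Simon–Lieb.** For $S\ni0$, put $\varpi(y)=1_{y\notin S}\sum_{x\in S}G^S(0,x)J_{xy}$ and $\varphi(S)=\sum_y\varpi(y)$. Then
$$G(0,x)\le G^S(0,x)+\sum_y\varpi(y)G(y,x).\tag{A.2}$$
Likewise $\langle\sigma_0\rangle_h\le\sum_y\varpi(y)\langle\sigma_y\rangle_h$ if $h\ge0$ vanishes on $S$. We call $S$ a *Simon–Lieb set* if $\varphi(S)\le1/2$.

**Ding–Song–Sun** [DSS]. For real $g$ and $h\ge0$, one has $\langle\sigma_x\rangle_{g+h}-\langle\sigma_x\rangle_{g-h}\le2\langle\sigma_x\rangle_h$. With FKG this gives, for all real fields,
$$|\langle\sigma_x\rangle_h-\langle\sigma_x\rangle_{h'}|\le2\langle\sigma_x\rangle_{|h-h'|},\qquad0\le\langle\sigma_x;\sigma_y\rangle_h\le G(x,y).\tag{A.3}$$

**Aizenman–Graham** [AG], [FFS, (12.50)]. Suppose that the model is translation invariant, with row sums $\asymp1$ and $\sum_xG(0,x)^2\lesssim1$. Then its susceptibility satisfies $\frac d{d\theta}\mathcal X(\theta J)|_{\theta=1}\gtrsim\mathcal X^2$ as soon as $\mathcal X\ge C$.

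**Reflection positivity.** On an even nearest-neighbour torus, Gaussian domination [FSS] states that $\langle e^{(h,\sigma)}\rangle\le\exp((h,(-\Delta)^{-1}h)/2\beta)$ when $\sum_xh_x=0$. It implies the infrared bound $\hat G(p)\lesssim\beta^{-1}|p|^{-2}$. The function $G$ decreases in each $|x_i|$ [MM]. Its plane sums are convex, by positivity of the transfer matrix. The analogous facts hold for (1.1).

A *ferromagnetic vector* is a limit in law of vectors whose coordinates are non-negative linear combinations of the spins of zero-field ferromagnets.

**Lemma A.1.** *Let $Y$ be a ferromagnetic vector with covariance $G$. Let $K$ be symmetric, with non-negative entries and $\|K\|\le1$, and let $0\le s<1/\|G\|$. The law of $Y$ tilted by $e^{s(Y,KY)/2}$ is ferromagnetic, and its covariance is entrywise at most $(1-sGK)^{-1}G$. Moreover,*
$$\log\mathbb E\,e^{s[(Y,KY)-\mathbb E(Y,KY)]/2}\le\frac{s^2\|G\|_{HS}^2}{(1-s\|G\|)^2}.$$

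*Proof.* For finitely many spins the tilt adds ferromagnetic couplings. Lebowitz's inequality gives $\partial_sG_s\le G_sKG_s$ and $\operatorname{Var}_s(Y,KY)\le2\|G_s\|_{HS}^2$. Integrate these bounds. The same bounds for a slightly larger $s$ justify the passage to the limit. ∎

### A.2 Currents and backbones

Let $\mathbf P^A$ be the random current measure with sources $A$, and let $\mathcal C_v$ be the cluster of $v$ in the sum of two independent currents. The switching lemma [A] and [AD, Proposition A.3] give
$$\begin{aligned}G(v,y)\mathbf P^{vy,\emptyset}[w\in\mathcal C_v]&=G(v,w)G(w,y),\\ G(v,y)\mathbf P^{vy,\emptyset}[w,w'\in\mathcal C_v]&\le G(v,w)G(w,w')G(w',y)+(w\leftrightarrow w').\end{aligned}\tag{A.4}$$
Switching and then conditioning on $\mathcal C_u$ gives
$$\langle\sigma_x\sigma_y;\sigma_u\sigma_v\rangle=G(u,x)\mathbf E^{ux,\emptyset}[G_{\mathcal C_u}(v,y)]+(x\leftrightarrow y).\tag{A.5}$$
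Conditioning a single current on the clusters that meet $D$ gives $G(v,w)\mathbf P^{vw}[v\not\leftrightarrow D]\le G_D(v,w)$. With (A.4), this yields
$$0\le G(v,w)-G_D(v,w)\le\sum_{z\in D}G(v,z)G(z,w).\tag{A.6}$$

To define the *backbone* [AF, FFS], order the edges and take a graph in the high-temperature expansion of $G(x,y)$. Start from $x$. At each vertex, examine the edges not yet examined, in order, and follow the first one that is present. Stop on reaching $y$. If $\omega$ is the resulting path and $\bar\omega$ is the set of examined edges, then
$$G(x,y)=\sum_{\omega:x\to y}\varrho(\omega),\qquad\varrho(\omega)=\frac{\Xi(E\setminus\bar\omega)}{\Xi(E)}\prod_{e\in\omega}\tanh J_e.$$
Here $\Xi(E)$ is the total weight of the even subgraphs of the edge set $E$. By Griffiths' inequality, the ratio decreases in every coupling.

Cutting the path at first visits gives
$$\sum_{\omega:x\to y}\varrho(\omega)\,1[\omega\text{ first visits }z_1,\dots,z_j\text{ in this order}]\le G(x,z_1)\cdots G(z_j,y).\tag{A.7}$$
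Aizenman's intersection formula [A] implies
$$-\langle\sigma_x;\sigma_y;\sigma_{x'};\sigma_{y'}\rangle\ge2\sum_{\omega:x\to y}\ \sum_{\omega':x'\to y'}\varrho(\omega)\varrho(\omega')\,1[\omega\text{ meets }\omega'].\tag{A.8}$$

## Appendix B. Tree bounds

We use the following theorem. For a zero-field ferromagnet, $(-1)^{n-1}$ times the joint cumulant of any $2n$ spins, with repetitions allowed, is non-negative [S] and non-decreasing in each coupling. The monotonicity is [CJN, Theorem 1], and its corrected proof is in the erratum to that paper.

Write $A\preceq B$ if every coefficient of the power series $A$ is bounded in absolute value by the corresponding coefficient of $B$. Let $M_x(h)$ be the Taylor series of $m_x(h)=\langle\sigma_x\rangle_h$, with all coefficients replaced by their absolute values.

**Lemma B.1.** *We have $M\preceq\bar M$, where $\bar M$ is the formal solution of*
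$$\bar M=Gh+G\big(\bar M^2\cdot(2+J)\bar M\big).$$

*Proof.* Put $\Phi(h)=\log\langle e^{(h,\sigma)}\rangle$. Then
$$\partial_{J_{uv}}\Phi=m_um_v+\big(\partial_{h_u}m_v-G(u,v)\big).$$
In degree $2j$, the left side and $m_um_v$ have sign $(-1)^{j-1}$, while the bracket has the opposite sign. Hence $\partial_{J_{uv}}\Phi\preceq M_uM_v$. By monotonicity, the same majorant works for all smaller couplings.

Explore the backbone from $x$ to the ghost vertex, examining the ghost edge first at every site. This gives
$$m_x(h)=\sum_y\sum_{\omega:x\to y}\varrho(\omega)\,\sinh h_y\prod_{z\in\omega\setminus y}\cosh h_z\;e^{\Phi_\omega(h)-\Phi(h)}.$$
Here $\Phi_\omega$ is obtained by deleting the edges of $\bar\omega$ and setting $h=0$ on the sites of $\omega$. Performing these two operations in turn, we find
$$\Phi-\Phi_\omega\preceq\sum_{z\in\omega}\big(M_z(JM)_z+h_zM_z\big).$$

Since $h_z\preceq M_z$, the factor multiplying $\varrho(\omega)$ is majorised by $h_y\exp\sum_{z\in\omega}v_z$, where $v=M\cdot(2+J)M$. Expand the exponential, order the sites by first visit, and apply (A.7). The result is $M\preceq\sum_{j\ge0}(Gv)^jGh$. The series $\bar M$ satisfies the corresponding equality, so the lemma follows by induction on the degree. ∎

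Thus the cumulant of $n$ spins is bounded by a sum of at most $C^nn!$ tree diagrams. Each has $n$ external lines, $n/2-1$ four-valent vertices and $n/2-2$ internal lines.

In a scheme, the rescaled field carries a factor $V^{-3n/4}$. Each line contributes $V^{1/2}$, and the position of the tree contributes $V$. These powers cancel. Each internal line leaves a factor $O(\chi_r)$, and the range of $J$ tends to zero on the scale of $\mathbb T^3$. Passing to the limit gives (2.2).
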